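\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\newcommand{\D}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}

\title{Sparse Roundtrip Spanners under Failures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The roundtrip distance between two vertices of a directed graph is the length of a shortest
closed walk through both. We ask for a sparse subgraph that approximates all roundtrip distances
after any $f$ edges or vertices fail. Such subgraphs are well understood in undirected graphs,
and in directed graphs without failures. For directed graphs with failures, near-linear size was
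recently achieved for strong connectivity, with no control on distances
[Hoppenworth, Saranurak and Wang, FOCS'25]. We obtain bounded stretch. Our results, for
$n$-vertex digraphs with weights in $\{0\}\cup[1,W]$, are as follows.
\begin{itemize}
\item For every fixed $f$ and every $k\ge1$, there is an $f$-fault-tolerant roundtrip spanner with
stretch $O(k)$ and $n^{1+1/k}(\log n)^{O(f)}\log(nW)$ edges. The constant in the stretch is
independent of $f$. To our knowledge, no subquadratic bound was known for weighted graphs
and $f\ge2$, and no bound below $n^{3/2}$ was known for $f=1$.
\item In particular, stretch $O(\log n)$ is possible with a near-linear number of edges.
\item The trade-off is optimal up to the constant in the stretch and the logarithmic factors.
Unlike in the fault-free case, some dependence on $W$ is unavoidable, even for one failure.
\end{itemize}
\end{abstract}

\section{Introduction}

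A spanner replaces a network by a sparse subgraph in which distances grow by a bounded factor.
Since links and nodes fail, one would like this guarantee to survive the loss of a few of them.
In undirected graphs it can, at little cost: for a constant number of failures,
$O(n^{1+1/k})$ edges suffice for stretch $2k-1$~\cite{CLPR,DK,BP}.

In directed graphs one-way distances cannot be sparsified, as a complete bipartite graph oriented
from left to right shows. The standard substitute is the \emph{roundtrip distance}
$\rho_G(u,v)=d_G(u,v)+d_G(v,u)$ of Cowen and Wagner~\cite{CW}. Without failures it admits
essentially the same spanners as an undirected metric~\cite{RTZ,CDG}. This paper shows that
it also admits sparse fault-tolerant spanners. We work with edge failures.
Section~\ref{sec:prelim} reduces vertex failures to them.

\subsection{Roundtrip Spanners}

\begin{definition}[Fault-tolerant roundtrip spanner]
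A spanning subgraph $H$ of a weighted digraph $G$ is an \emph{$f$-fault-tolerant roundtrip
spanner with stretch $\alpha$} if $\rho_{H-F}(u,v)\le\alpha\cdot\rho_{G-F}(u,v)$ for all vertices
$u,v$ and all sets $F$ of at most $f$ edges.
\end{definition}

Such a subgraph must preserve the strongly connected components of every $G-F$, and this alone
proved difficult. Chakraborty and Choudhary~\cite{CC} achieved it with
$\widetilde O(f2^fn^{2-1/f})$ edges, and Hoppenworth, Saranurak and Wang~\cite{HSW} improved the
bound to $O(f4^fn\log n)$. Neither result bounds the stretch.

We have found no earlier treatment of the bounded-stretch problem, so we record what known tools
give. Closed walks with at most $\ell$ edges can be handled by taking fault-free spanners of
$\widetilde O(\ell^f)$ random subgraphs, as in~\cite{DK,WY}. Longer walks meet a hitting set of
$\widetilde O(n/\ell)$ vertices, each of which needs a single-source fault-tolerant structure.
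For $f=1$ the structure of~\cite{BCHR} yields $\widetilde O(n^{3/2+1/(2k)})$ edges when $W$ is
polynomial, and this is at least $n^{3/2}$ however large the stretch. For $f\ge2$ and general
weights we know of no published structure that completes the argument. Exact preservers cannot,
since they may need $\Omega(n^2)$ edges for one pair and two failures~\cite{BGPV}.

The question is therefore whether $n^{1+\delta}$ edges suffice for constant stretch, for every
fixed $f$ and $\delta>0$. They do. Throughout, $O_f(\cdot)$ hides a factor $(2f)^{O(f)}$.

\begin{theorem}[Upper Bound]\label{thm:main}
Let $f,k\ge1$ be integers. Every $n$-vertex digraph with weights in $\{0\}\cup[1,W]$ has an
$f$-fault-tolerant roundtrip spanner with stretch $O(k)$ and
\[
O_f\big(n^{1+1/k}\cdot\log^{6f+7}n\cdot\log(nW)\big)
\]
edges. The constant in the stretch is absolute. A Las Vegas algorithm finds the spanner with an
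expected $n^{O(f)}\log(nW)$ operations on real numbers. The same holds for vertex failures.
\end{theorem}

Taking $k=\lceil\log n\rceil$ gives stretch $O(\log n)$ with
$O_f(n\log^{6f+7}n\log(nW))$ edges. Two simple constructions show how far the theorem can be
improved.

\begin{theorem}[Lower Bounds]\label{thm:lb}
Let $\alpha\ge1$.
\begin{enumerate}
\item[(a)] For all large $n$, there is an unweighted $n$-vertex digraph whose roundtrip spanners
with stretch $\alpha$ have $n^{1+\Omega(1/\alpha)}$ edges, even for $f=0$.
\item[(b)] For all $n\ge2$ and $W\ge1$, there is an $n$-vertex digraph with weights in
$\{0\}\cup[1,W]$ whose $1$-fault-tolerant roundtrip spanners with stretch $\alpha$ have
$\Omega(n\cdot\min\{n,\log W/\log(2\alpha)\})$ edges.
\end{enumerate}
\end{theorem}

Part (a) is the usual girth bound. Part (b) has no fault-free counterpart, because the size bound
of~\cite{CDG} does not depend on $W$. Table~\ref{tab} compares the upper bounds.

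\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|c|c|c|c|}
\hline
\textbf{Failures} & \textbf{Stretch} & \textbf{Edges} & \textbf{Source}\\ \hline
$0$ & $2k-1$ & $\widetilde O(n^{1+1/k})$ & \cite{CDG}\\ \hline
$1$ & $O(k)$ & $\widetilde O(n^{3/2+1/(2k)})$ & implied by \cite{BCHR,CDG}\\ \hline
any fixed $f$ & no guarantee & $O(n\log n)$ & \cite{HSW}\\ \hline
any fixed $f$ & $O(k)$ & $\widetilde O(n^{1+1/k})$ & Theorem~\ref{thm:main}\\ \hline
\end{tabular}
\caption{Subgraphs that preserve roundtrips, for polynomially bounded $W$.}
\label{tab}
\end{table}

\subsection{Related Work}

Roditty, Thorup and Zwick~\cite{RTZ} built roundtrip spanners with stretch $2k+\eps$ by covering
each distance scale with clusters and keeping an in-tree and an out-tree in each cluster. Cen, Duan
and Gu~\cite{CDG} reached stretch $2k-1$ with $O(kn^{1+1/k}\log n)$ edges. We follow the same
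outline, but both the clusters and the trees have to be made fault-tolerant.

Baswana, Choudhary and Roditty~\cite{BCR} showed that $O(2^fn)$ edges preserve single-source
reachability under $f$ failures, and that this is tight. Baswana, Choudhary, Hussain and
Roditty~\cite{BCHR} preserved $(1+\eps)$-approximate single-source distances under one failure with
near-linear size. Chakraborty, Chatterjee and Choudhary~\cite{CCC} studied reachability for a
prescribed set of pairs. For strong connectivity, Lee and Fan~\cite{LF} showed that
$\Omega(n\log n)$ edges can be necessary under two failures, and Anand, Saranurak and
Wang~\cite{ASW} gave an oracle of almost linear size.

\subsection{Technical Overview}

\paragraph*{Comparison with pairwise preservers.}
The dual-failure preservers of Chakraborty, Chatterjee and Choudhary~\cite{CCC} rest on two ideas.
The first is that a surviving path can be taken to switch only once between a few fixed strands.
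The second is a dichotomy. Demands that pass through a small hitting set, or through a vertex of high
frequency, are served by single-source structures at those vertices. Every vertex has low frequency
among the remaining demands, so these can be served directly. Our switches resemble the first idea, and our covers use a loose
analogue of the second.

\paragraph*{One switch.}
Suppose that many paths join the same two vertices, and that each avoids its own set of $f$ failures.
Section~\ref{sec:switch} shows that one of them can switch to a suffix of another, without meeting
its own failures and at almost no loss in length. The number of paths needed is polynomial in the
number of length classes. This is a length-aware relative of the anti-isolation lemma of Pilipczuk
and Wahlstr\"om~\cite{PW}, which is also used in~\cite{HSW}.

\paragraph*{Replacing the trees.}
Section~\ref{sec:source} uses switches to build the single-source structure that each cluster needs.
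We buy the paths of a random sample of demands. Most other demands can then switch onto bought
paths and shed half of their unbought edges. We serve a constant fraction of the demands and repeat,
as with the sparsifiers with slack of~\cite{Bodwin,CCC}.

\paragraph*{Replacing the clusters.}
A single failure may separate a short cycle from the center of its cluster, so the fault-free
covers do not suffice. Section~\ref{sec:cover} measures the neighborhood of a vertex $x$ by a
potential $\Phi(x)$, which counts vertices with weights that decay exponentially in their
roundtrip distance from $x$. If some vertex of a cycle keeps enough potential after the failures,
a random ball serves the cycle. This replaces the hitting set.

For the other cycles we maintain a set of terminals, and we delete every failure set that lowers the
potential of many terminals. Cycles through deleted edges are postponed to a next level, which has
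half as many terminals. Now suppose that $x$ lies on unserved cycles of many different terminals.
By the switching lemma, under the failures of one of these cycles, $x$ can still reach an unharmed
terminal and be reached from another. It then inherits their potential, so that cycle was served
after all. Thus every vertex has low frequency, and each terminal can afford its own cluster.

The hierarchy of terminals, and the use of anti-isolation for demands cut off from most terminals,
follow~\cite{HSW}. Exponentially decaying potentials come from length-constrained expander
decompositions~\cite{HRG,HLSW}, and balls with geometrically distributed radii go back to Linial and
Saks~\cite{LS}. We prove everything we use from these techniques.

\subsection{Conclusion}

For a fixed number of failures, directed roundtrip distances have spanners with the fault-free
trade-off between size and stretch, up to logarithmic factors in the size and an absolute constant
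in the stretch. We have not optimized that constant, and our method does not reach stretch $2k-1$
with $\widetilde O(n^{1+1/k})$ edges. Whether this is possible remains open. It is also open whether
the exponent of $\log n$, or that of the running time, can be made independent of $f$.

\section{Preliminaries and Tools}\label{sec:prelim}

Let $G=(V,E)$ be a simple digraph with $n\ge2$ vertices and weights $w(e)\in\{0\}\cup[1,W]$.
Logarithms written $\log$ are to base $2$. We use the following notation.
\begin{itemize}
\item A \emph{failure set} is a set of at most $f$ edges. There are at most $(n^2+1)^f$ of them.
\item $H-F$ is the graph $H$ without the edges of $F$, and $H[X]$ is the subgraph induced by $X$.
\item $d_H(u,v)$ is the distance from $u$ to $v$ in $H$, and $\rho_H(u,v)=d_H(u,v)+d_H(v,u)$.
The function $\rho_H$ is symmetric and satisfies the triangle inequality.
\item Paths are simple, and $P[y,x]$ is the subpath of $P$ from $y$ to $x$.
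\end{itemize}

\paragraph*{Vertex failures.}
Split each vertex $v$ into an edge $(v_{in},v_{out})$ of weight $0$, and replace each edge $(u,v)$
by $(u_{out},v_{in})$. Failing $v$ corresponds to failing $(v_{in},v_{out})$. The roundtrip distance
between surviving vertices $u,v$ equals that between $u_{in}$ and $v_{in}$. Hence a spanner of the
split graph for edge failures gives a spanner of $G$ for vertex failures.

\paragraph*{Digraphs without large independent sets.}
We use the following standard fact twice.

\begin{lemma}\label{lem:degree}
Suppose that every $M+1$ vertices of a loopless digraph span at least one arc. Then, for every
integer $t\ge0$, at most $(2t+1)M$ vertices have in-degree at most $t$.
\end{lemma}

\begin{proof}
Every nonempty set of such vertices induces a subgraph with average total degree at most $2t$.
So they can be colored greedily with $2t+1$ colors, with no arc inside a color class.
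Each class has at most $M$ vertices.
\end{proof}

\section{Switching between Paths under Failures}\label{sec:switch}

Fix distinct vertices $z,x$ of any digraph and an integer $T\ge1$. A \emph{labeled family} consists
of $z$--$x$ paths $P_1,\dots,P_m$, failure sets $F_1,\dots,F_m$ with $F_i\cap E(P_i)=\emptyset$, and
labelings $\tau_i:V(P_i)\setminus\{x\}\to\{1,\dots,T\}$. Each $\tau_i$ must be non-increasing along
$P_i$. One should think of $\tau_i(y)$ as the rounded length of $P_i[y,x]$.

\begin{definition}[Switch]
For $i\ne l$, a \emph{switch from $l$ to $i$} is a vertex $y\ne x$ common to $P_i$ and $P_l$ such that
$\tau_i(y)\le\tau_l(y)$ and $P_i[y,x]$ contains no edge of $F_l$.
\end{definition}

\begin{lemma}[Switching Lemma]\label{lem:switch}
Every labeled family with more than $M(T):=T\,(4f^2T^3)^f$ paths has a switch.
\end{lemma}

\begin{proof}
Put $K=4f^2T^3$. By the pigeonhole principle it suffices to prove the following for $g=0,\dots,f$:
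if a family has no switch, all labels $\tau_i(z)$ are equal, and all $|F_i|\le g$, then $m\le K^g$.
We use induction on $g$.

Since $z$ is not a switch, $F_j$ meets $P_i$ whenever $i\ne j$. This proves the case $g=0$.
Let $g\ge1$ and suppose that $m>K^g$. For $i\ne j$, let $e(i,j)$ be the last edge of $F_j$ on $P_i$,
and let $\tau(i,j)$ be the label of its tail under $\tau_i$. We first observe, for distinct $i,j,l$:
\begin{equation}\label{eq:star}
\text{if $e(i,j)=e(l,j)$ and $\tau(i,j)\le\tau(l,j)$, then $e(i,l)$ is strictly after $e(i,j)$ on $P_i$.}
\end{equation}
Indeed, let $y$ be the tail of $e(i,j)$. It is not a switch from $l$ to $i$, so $F_l$ meets $P_i[y,x]$.
The edge $e(i,j)$ lies on $P_l$, so it is not in $F_l$.

\emph{Near pairs.} Let $b=\lfloor m/(2fT)\rfloor$. Then $2\le b\le m-1$ and $b\ge m/(4fT)$.
Call $(i,j)$ \emph{near} if fewer than $b$ indices $l\neq i$ have $e(i,l)$ strictly after $e(i,j)$
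on $P_i$. Every $i$ has at least $b$ near pairs $(i,j)$. Let $\tau^*(i)$ be the largest value of
$\tau(i,j)$ among them. If $(i,j)$ is not near, then $e(i,j)$ precedes the edges of all near pairs
of $i$, and so $\tau(i,j)\ge\tau^*(i)$. Choose a set $I$ of at least $m/T\ge2fb$ indices on which
$\tau^*(i)$ takes a common value $\tau^*$.

\emph{Large parts.} For an index $j$ and $e\in F_j$, let $I(j,e)=\{i\in I\setminus\{j\}:e(i,j)=e\}$.
At most $f$ such parts cover $I\setminus\{j\}$, and $|I|-1>fb$. So we can choose $e_j\in F_j$ with
$|I(j,e_j)|>b$. We claim that
\begin{equation}\label{eq:large}
\text{no pair $(i,j)$ with $i\in I(j,e_j)$ is near.}
\end{equation}
If $i$ minimizes $\tau(i,j)$ over this part, then \eqref{eq:star} applies to each of the other members
$l$, of which there are at least $b$. So $(i,j)$ is not near. It follows that the minimum is at least
$\tau^*$. A near pair has $\tau(i,j)\le\tau^*$, so it would attain the minimum, and we have just excluded
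this.

\emph{Removing one failure.} There are at least $mb/T$ near pairs $(i,j)$ with $i\in I$. Group them
by the triple $(j,e(i,j),\tau(i,j))$, which takes at most $mfT$ values. Some group, say with triple
$(j,e,\tau)$, consists of the pairs $(i,j)$ with $i$ in a set $I'\subseteq I$ of size
\[
|I'|\ge\frac{b}{fT^2}\ge\frac mK>K^{g-1}.
\]
Let $i,l\in I'$ be distinct. By \eqref{eq:star}, $e(i,l)$ is after $e(i,j)$ on $P_i$, so $(i,l)$ is
also near. By \eqref{eq:large}, $e(i,l)\ne e_l$.

Let $z'$ be the tail of $e$. Consider the family of paths $P_i[z',x]$, $i\in I'$, with failure sets
$F_i\setminus\{e_i\}$ and the same labels. All labels at $z'$ equal $\tau$. For distinct $i,l\in I'$,
a suffix of $P_i$ meets $F_l$ exactly when it contains $e(i,l)$, and hence exactly when it meets
$F_l\setminus\{e_l\}$. So the new family has no switch. By induction $|I'|\le K^{g-1}$,
a contradiction.
\end{proof}

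We will also need the case of constant labels. Put $M_0=M(1)=(4f^2)^f$.

\begin{corollary}\label{cor:targets}
Let $x$ be a vertex of a weighted digraph $\Gamma$. For $i=1,\dots,m$, let $Q_i$ be an $x$--$c_i$ path
of length at most $L$ that avoids a failure set $F_i$. If $m>M_0$, then
$d_{\Gamma-F_l}(x,c_i)\le2L$ for some $i\ne l$.
\end{corollary}

\begin{proof}
Extend each $Q_i$ by an edge from $c_i$ to a common new vertex, and give every vertex label $1$.
Lemma~\ref{lem:switch} yields a switch $y$ from some $l$ to some $i$. The walk that follows
$Q_l[x,y]$ and then $Q_i[y,c_i]$ avoids $F_l$.
\end{proof}

\section{A Single-Source Structure for One Distance Scale}\label{sec:source}

The following lemma takes the place of a shortest-path tree inside a cluster.

\begin{lemma}\label{lem:source}
Let $G'$ be a subgraph of $G$, or of its reverse, with $N$ vertices. Let $z\in V(G')$ and $R>0$.
There is a subgraph $H\subseteq G'$ with $O_f(N\log^{6f+4}n)$ edges such that, for every vertex $v$ and
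failure set $F$,
\[
d_{G'-F}(z,v)\le R\quad\Longrightarrow\quad d_{H-F}(z,v)\le4R .
\]
\end{lemma}

In this section we measure lengths with the weights $w(e)+R/n$. A \emph{request} is a pair $p=(v,F)$
that satisfies the premise of the lemma. Write $F_p$ for its failure set. Each request holds a $z$--$v$
path $P_p$ that avoids $F_p$, initially of length at most $2R$. The graph $H$ starts with no edges,
and an edge is \emph{new} while it is not in $H$.

We work in phases. A phase starts with a bound $\ell\ge1$ on the number of new edges of every $P_p$.
It ends with the bound $\lfloor\ell/2\rfloor$, and it lengthens each path by a factor of at most
$1+\eps$, where $\eps=1/(2\log n+2)$. Starting from $\ell=n$, after at most $\log n+1$ phases every
path lies in $H$. All lengths stay below $2R\sqrt e<4R$ throughout.

Suppose that $P_p$ and $P_{p'}$ both visit $x$. We say that $p'$ \emph{helps} $p$ at $x$ if there is a
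vertex $y$, strictly before $x$ on both paths, such that $P_{p'}[y,x]$ avoids $F_p$ and is at most
$1+\eps$ times as long as $P_p[y,x]$. Label each vertex $y$ before $x$ on $P_p$ by
$1+\lfloor\log_{1+\eps}(\sigma n/R)\rfloor$, where $\sigma\in[R/n,4R]$ is the length of $P_p[y,x]$.
There are $T=O(\log^2n)$ labels. Put $M=M(T)=O_f(\log^{6f+2}n)$. By Lemma~\ref{lem:switch}, among any
$M+1$ requests whose paths visit $x\ne z$, one helps another at $x$.

\medskip\noindent
\textbf{Procedure for one round of a phase with bound $\ell$:}
\begin{enumerate}
\item Let $\D$ be the set of requests whose paths have more than $\ell/2$ new edges. If $\D$ is empty,
end the phase. Let $\D_x\subseteq\D$ consist of the requests whose paths enter $x$ by a new edge.
\item Sample each request of $\D$ independently with probability
$\pi=\min\{1,\,32MN/(|\D|\ell)\}$. Add the sampled paths to $H$.
\item Call a pair $(p,x)$ with $p\in\D_x$ \emph{stuck} if no sampled request of $\D_x\setminus\{p\}$
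helps $p$ at $x$. Reroute each $p\in\D$ that has at most $\ell/2$ stuck pairs, as follows.
Scan $P_p$ backwards from its end. At the current vertex $x$, keep the entering edge if
$p\notin\D_x$ or $(p,x)$ is stuck. Otherwise replace $P_p[y,x]$ by the subpath of a sampled helper, and
continue from $y$. Finally, remove any cycles.
\end{enumerate}
Step 3 always refers to the paths as they were at the start of the round.

\paragraph*{Correctness of a round.}
The replaced subpaths of $P_p$ are edge-disjoint, so its length grows by a factor of at most $1+\eps$.
The replacements avoid $F_p$ and lie in $H$. Every remaining new edge belongs to a stuck pair, so there
are at most $\ell/2$ of them. Thus a request is rerouted at most once in each phase.

\paragraph*{Size of the subgraph.}
We show that, with probability at least $1/4$, a round adds at most $64MN$ edges and leaves at most
$|\D|/2$ requests with more than $\ell/2$ new edges. This is immediate if $\pi=1$, so let $\pi<1$.

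Fix $x$, and draw an arc from $p'$ to $p$ if $p'\ne p$ are in $\D_x$ and $p'$ helps $p$ at $x$.
A request of in-degree $j$ is stuck at $x$ with probability
$(1-\pi)^j=\sum_{t\ge j}\pi(1-\pi)^t$. By Lemma~\ref{lem:degree}, the expected number of stuck pairs at
$x$ is at most
\[
\sum_{t\ge0}(2t+1)M\,\pi(1-\pi)^t\le\frac{2M}{\pi}.
\]
So the expected total is at most $2MN/\pi=|\D|\ell/16$, and in expectation at most $|\D|/8$ requests have
more than $\ell/2$ stuck pairs. By Markov's inequality, their number is at most $|\D|/2$ with probability
at least $3/4$. The expected number of added edges is at most $\pi|\D|\ell=32MN$, so at most $64MN$ are
added with probability at least $1/2$.

In each round we redraw the sample until both events hold. There are $n^{O(f)}$ requests, so a phase has
$O(f\log n)$ rounds. Altogether $H$ has $O(fMN\log^2n)$ edges. The original weights are no larger than
the modified ones, and Lemma~\ref{lem:source} follows.

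\section{Fault-Tolerant Roundtrip Covers}\label{sec:cover}

Fix a scale $L>0$ and an integer $h$ with $1\le h\le\log n$. Put
\[
\theta=n^{1/h}\ge2,\qquad R=(h+13)L .
\]
For all $u\ne v$ and every failure set $F$ with $\rho_{G-F}(u,v)\le L$, fix a closed walk $C$ in $G-F$
of length at most $L$ through $u$ and $v$. We call $(C,F)$ a \emph{demand}. There are at most
$D=n^2(n^2+1)^f$ demands.

\begin{definition}[Cluster]
A \emph{cluster} is a pair $(z,X)$ with $z\in X\subseteq V$. Its \emph{size} is $|X|$. It \emph{serves}
a demand $(C,F)$ if every vertex $v$ of $C$ lies in $X$ and satisfies $\rho_{G[X]-F}(z,v)\le R$.
\end{definition}

\begin{theorem}\label{thm:cover}
There is a family of clusters of total size $O_f(n\theta^{11}\log^3n)$ that serves every demand.
\end{theorem}

We derive the theorem from the following statement about one level of terminals.

\begin{lemma}\label{lem:level}
For every $U\subseteq V$ there are a set $U'\subseteq V$ with $|U'|\le|U|/2$, and a family of clusters
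of total size $O_f(n\theta^{11}\log^2n)$, that serves every demand whose walk meets $U$ and avoids $U'$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
Start with $U_0=V$, and obtain $U_{i+1}$ by applying Lemma~\ref{lem:level} to $U_i$. After at most
$\log n+1$ applications the set is empty. A demand is served at the last level $i$ for which its walk
meets $U_i$.
\end{proof}

The rest of the section proves Lemma~\ref{lem:level}. We call the vertices of $U$ \emph{terminals}.
For a subgraph $\Gamma$ of $G$ and vertices $x,z$ of $\Gamma$, define
\[
\kappa_\Gamma(x,z)=\theta^{-\rho_\Gamma(x,z)/L},\qquad
\Phi_\Gamma(x)=\sum_{z\in V(\Gamma)}\kappa_\Gamma(x,z),
\]
where $\theta^{-\infty}=0$. Then $1\le\Phi_\Gamma(x)\le n$, and deleting edges or other vertices cannot
increase $\Phi_\Gamma(x)$. By the triangle inequality,
\begin{equation}\label{eq:smooth}
\rho_\Gamma(x,y)\le L\quad\Longrightarrow\quad
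\kappa_\Gamma(x,z)\le\theta\,\kappa_\Gamma(y,z)\ \text{ for all $z$, and }\
\Phi_\Gamma(x)\le\theta\,\Phi_\Gamma(y).
\end{equation}
Set
\[
\eta=\frac1{8\theta^2},\qquad q=\Big\lceil\frac{2f\ln n}{\eta}\Big\rceil,\qquad
\lambda=8\theta^{11}\ln(4D).
\]
A terminal $c$ of $\Gamma$ is \emph{harmed} by a failure set $F$ if
$\Phi_{\Gamma-F}(c)<(1-\eta)\Phi_\Gamma(c)$.

\medskip\noindent
\textbf{Procedure to construct the clusters for $U$:}\\
Start with $\Gamma=G$ and $U'=\emptyset$. For $t=n,n/2,n/4,\dots$, as long as $t\ge1$, run the following
\emph{stage}.
\begin{enumerate}
\item While some failure set $F\subseteq E(\Gamma)$ harms at least $q$ terminals of $\Gamma$, delete the
edges of $F$ from $\Gamma$ and add their heads to $U'$.
\item Let $Z=\{x\in V(\Gamma):\Phi_\Gamma(x)>t/2\}$. A demand $(C,F)$ is \emph{due} if $C$ lies in
$\Gamma$ and meets both $U$ and $Z$. A due demand is \emph{anchored} if some vertex $x$ of $C$ has
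$\Phi_{\Gamma-F}(x)\ge t/(4\theta^9)$.
\item For each $z\in V(\Gamma)$ and $j\in\{1,\dots,h+13\}$, let
$B(z,j)=\{y\in V(\Gamma):\rho_\Gamma(z,y)\le jL\}$. Output the cluster $(z,B(z,j))$ independently with
probability $\min\{1,\lambda\theta^{-j}/t\}$.
\item Assign each due demand that is not anchored to one terminal on its walk. For each terminal $c$ that
receives a demand, let $X_c$ be the set of vertices on the walks assigned to $c$, and output $(c,X_c)$.
\item Delete the vertices of $Z$ from $\Gamma$.
\end{enumerate}

By Step 5 and monotonicity, $\Phi_\Gamma(x)\le t$ for every vertex of $\Gamma$ throughout stage $t$.
In the last stage $t/2<1$, so all remaining vertices are deleted.

\paragraph*{Size of the set $U'$.}
Each deletion in Step 1 multiplies the potential of at least $q$ terminals by a factor below
$1-\eta\le e^{-\eta}$. The potential of a terminal never increases, and it lies in $[1,n]$ until the
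terminal is deleted. So, over all stages, a terminal is harmed by at most $(\ln n)/\eta$ deleted sets.
It follows that $|U'|\le f|U|\ln n/(\eta q)\le|U|/2$.

\paragraph*{Anchored demands.}
In the next two claims, $\Gamma$ is the graph after Step 1 of stage $t$.

\begin{claim}\label{clm:balls}
With probability at least $1/4$, the clusters of Step 3 have total size at most $4\lambda n$ and serve
every anchored demand.
\end{claim}

\begin{proof}
The expected number of chosen balls that contain a vertex $y$ is at most
\[
\sum_{z}\ \sum_{j\ge\rho_\Gamma(z,y)/L}\frac{\lambda\theta^{-j}}t\le\frac{2\lambda\,\Phi_\Gamma(y)}t\le2\lambda .
\]
So the total size is at most $4\lambda n$ with probability at least $1/2$.

Let $(C,F)$ be anchored at $x$. Call $z$ \emph{close} if $\rho_{\Gamma-F}(x,z)\le(h+12)L$. The other
vertices contribute at most $n\theta^{-h-12}=\theta^{-12}\le t/(8\theta^9)$ to $\Phi_{\Gamma-F}(x)$.
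Hence the close vertices contribute at least $t/(8\theta^9)$.

For a close $z$ put $j(z)=\lceil\rho_{\Gamma-F}(x,z)/L\rceil+1\le h+13$. Go from $z$ to $x$ by a shortest
path in $\Gamma-F$, then around $C$, and then back to $z$ by a shortest path in $\Gamma-F$. This closed walk
avoids $F$ and has length at most $j(z)L\le R$. It passes through $z$, so all its vertices are in
$B(z,j(z))$. Thus that ball serves the demand.

If one of these balls is chosen with probability $1$, we are done. Otherwise, since
$\theta^{-j(z)}\ge\theta^{-2}\kappa_{\Gamma-F}(x,z)$, their probabilities sum to at least
$\lambda/(8\theta^{11})=\ln(4D)$. So none is chosen with probability at most $1/(4D)$. By a union bound,
all anchored demands are served with probability at least $3/4$.
\end{proof}

We repeat Step 3 until the conclusion of the claim holds.

\paragraph*{Demands that are not anchored.}
The cluster $(c,X_c)$ contains the whole walk of each demand assigned to $c$, so it serves these demands.
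We must show that the sets $X_c$ have small overlap.

\begin{claim}\label{clm:frequency}
Every vertex lies in fewer than $4qM_0$ of the sets $X_c$ of one stage.
\end{claim}

\begin{proof}
Suppose that $x$ lies in $X_{c_i}$ for distinct terminals $c_1,\dots,c_m$, where $m\ge4qM_0$. For each $i$,
choose a demand $(C_i,F_i)$ assigned to $c_i$ whose walk contains $x$. Then
$\rho_{\Gamma-F_i}(x,c_i)\le L$. We will show that one of these demands is anchored, which is a contradiction.

Define two digraphs on $\{1,\dots,m\}$. For $i\ne l$, the first has an arc from $i$ to $l$ if
$d_{\Gamma-F_l}(x,c_i)\le2L$, and the second has one if $d_{\Gamma-F_l}(c_i,x)\le2L$. Apply
Corollary~\ref{cor:targets} to $\Gamma$ and to its reverse. In each digraph, every $M_0+1$ vertices span
an arc. By Lemma~\ref{lem:degree}, each has at most $(2q-1)M_0$ vertices of in-degree less than $q$.
So some $l$ has in-degree at least $q$ in both. Put $F=F_l$. After Step 1, $F$ harms fewer than $q$
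terminals. Hence there are terminals $a,b\in\{c_1,\dots,c_m\}$, not harmed by $F$, with
\[
d_{\Gamma-F}(x,a)\le2L,\qquad d_{\Gamma-F}(b,x)\le2L,\qquad
\rho_\Gamma(x,a)\le L,\qquad\rho_\Gamma(x,b)\le L .
\]

Consider the vertices $z$ with $\rho_\Gamma(x,z)<\infty$. Call $z$ \emph{lost for $a$} if
$\rho_{\Gamma-F}(a,z)>\rho_\Gamma(a,z)+L$, and similarly for $b$. If $z$ is lost for $a$, then
$\kappa_{\Gamma-F}(a,z)\le\kappa_\Gamma(a,z)/2$, because $\theta\ge2$. As $a$ is not harmed, these
vertices contribute at most $2\eta\,\Phi_\Gamma(a)$ to $\Phi_\Gamma(a)$. Using \eqref{eq:smooth} twice,
\[
\sum_{z\text{ lost for }a}\kappa_\Gamma(x,z)\le2\eta\theta\,\Phi_\Gamma(a)
\le2\eta\theta^2\,\Phi_\Gamma(x)=\frac{\Phi_\Gamma(x)}4 .
\]
The same holds for $b$. So the vertices lost for neither contribute at least half of $\Phi_\Gamma(x)$.

Let $z$ be such a vertex. Failures cannot shorten a distance, so each of the two one-way distances between
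$a$ and $z$ grows by at most $L$, and likewise for $b$. Therefore
\begin{align*}
d_{\Gamma-F}(x,z)&\le2L+d_{\Gamma-F}(a,z)\le3L+d_\Gamma(a,z)\le4L+d_\Gamma(x,z),\\
d_{\Gamma-F}(z,x)&\le2L+d_{\Gamma-F}(z,b)\le3L+d_\Gamma(z,b)\le4L+d_\Gamma(z,x).
\end{align*}
Thus $\kappa_{\Gamma-F}(x,z)\ge\theta^{-8}\kappa_\Gamma(x,z)$, and
$\Phi_{\Gamma-F}(x)\ge\Phi_\Gamma(x)/(2\theta^8)$.

Finally, $C_l$ contains both $x$ and a vertex of $Z$, so $\Phi_\Gamma(x)\ge t/(2\theta)$ by
\eqref{eq:smooth}. Hence $\Phi_{\Gamma-F}(x)\ge t/(4\theta^9)$, and $(C_l,F_l)$ is anchored.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:level}]
We have shown that $|U'|\le|U|/2$. Let $(C,F)$ be a demand whose walk meets $U$ and avoids $U'$.
No edge of $C$ is ever deleted in Step 1, since its head would be in $U'$. Every vertex is eventually
deleted in Step 5, so there is a first stage in which $C$ meets $Z$. In that stage the demand is due, and it is
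served by Step 3 or Step 4.

By Claims~\ref{clm:balls} and~\ref{clm:frequency}, the clusters of one stage have total size at most
$4\lambda n+4qM_0n=O_f(n\theta^{11}\log n)$. There are at most $\log n+1$ stages.
\end{proof}

\section{Construction of the Spanner}

We now prove Theorem~\ref{thm:main}. Let $h=\min\{11k,\lfloor\log n\rfloor\}$. Then either
$\theta^{11}=n^{1/k}$ or $\theta\le4$, so $\theta^{11}=O(n^{1/k})$.

\medskip\noindent
\textbf{Procedure to construct the spanner $H$:}
\begin{enumerate}
\item For every integer power of two $L$ with $1/(64(h+13))\le L\le4nW$, compute the clusters of
Theorem~\ref{thm:cover} for scale $L$.
\item For each cluster $(z,X)$ of scale $L$, apply Lemma~\ref{lem:source} with source $z$ and
$R=(h+13)L$, once to $G[X]$ and once to its reverse.
\item Let $H$ be the union of the resulting subgraphs, with all edges in their original orientation.
\end{enumerate}

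\paragraph*{Size of the spanner.}
There are $O(\log(nW))$ scales. At each scale the clusters have total size $O_f(n^{1+1/k}\log^3n)$, and a
cluster $(z,X)$ contributes $O_f(|X|\log^{6f+4}n)$ edges. The product is the claimed bound.

\paragraph*{Stretch of the spanner.}
Let $u\ne v$, let $F$ be a failure set, and let $L$ be any of our scales with $\rho_{G-F}(u,v)\le L$.
Some cluster $(z,X)$ serves the corresponding demand. So the four one-way distances between $z$ and $u,v$
in $G[X]-F$ are at most $R$. By Lemma~\ref{lem:source}, they are at most $4R$ in $H-F$. Hence
\[
\rho_{H-F}(u,v)\le16(h+13)L .
\]
If $\rho_{G-F}(u,v)$ is positive and finite, it lies in $[1,2nW]$, and we can choose
$L<2\rho_{G-F}(u,v)$. The stretch is then at most $32(11k+13)=O(k)$. If $\rho_{G-F}(u,v)=0$, choose the
smallest scale. The right side is then less than $1$, so $\rho_{H-F}(u,v)=0$.

\paragraph*{Construction time.}
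At each scale there are $n^{O(f)}$ failure sets, requests and demands, and we list them explicitly.
Step 1 of a stage is carried out by trying all failure sets, and each deletion removes at least one edge.
Every random step succeeds with probability at least $1/4$, and its success can be checked by shortest-path
computations. So each scale takes an expected $n^{O(f)}$ operations, counting the evaluation of a power as
one operation. Vertex failures were treated in Section~\ref{sec:prelim}. This completes the proof of
Theorem~\ref{thm:main}.

\section{Lower Bounds}

We prove the two parts of Theorem~\ref{thm:lb}.

\paragraph*{Dependence on the stretch.}
There are undirected $n$-vertex graphs with girth greater than $\alpha+1$ and $n^{1+\Omega(1/\alpha)}$
edges (see~\cite{ADDJS}). Replace each edge $\{u,v\}$ by two opposite edges of weight $1$. If a subgraph
keeps neither of them, the roundtrip distance between $u$ and $v$ rises from $2$ to more than $2\alpha$.
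This proves (a).

\paragraph*{Dependence on the weights.}
We use a weighted form of the gadget of Parter and Peleg~\cite{PP}. Let
\[
\mu=\min\{\lfloor n/2\rfloor,\ 1+\lfloor\log W/\log(2\alpha)\rfloor\}.
\]
Take a directed path $p_1,\dots,p_\mu$ whose edges have weight $0$. For each of the other $n-\mu$ vertices
$v$, add an edge $(v,p_1)$ of weight $0$, and an edge $(p_i,v)$ of weight $(2\alpha)^{\mu-i}\le W$ for
every $i$.

Fix $i$ and $v$. Fail the edge $(p_i,p_{i+1})$, or no edge if $i=\mu$. The path vertices reachable from $p_1$
are now $p_1,\dots,p_i$, and the roundtrip distance between $p_1$ and $v$ is $(2\alpha)^{\mu-i}$. Without the
edge $(p_i,v)$, a walk from $p_1$ must enter $v$ from some $p_j$ with $j<i$, so its length is at least
$2\alpha$ times as large. Every spanner therefore contains all $\mu(n-\mu)$ edges $(p_i,v)$. This proves (b).

\end{document}
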